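\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\usepackage{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\cov}{\operatorname{covol}}
\newcommand{\nrd}{\operatorname{nrd}}
\newcommand{\bs}{\backslash}
\newcommand{\ve}{\varepsilon}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
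\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fv}{\mathfrak{v}}

\begin{document}

\title[The sup-norm of Eisenstein series over number fields]{The sup-norm of Eisenstein series over number fields, and its exact order over CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the unitary Eisenstein series on $GL_2$ over an arbitrary number field with exponent $1/3$ at each real place and $1/2$ at each complex place. The bound is uniform in the point, in all spectral parameters and in the square-free level. Over every CM field we prove a matching lower bound, which determines the sup-norm exponent. The exponent $1/2$ also holds for unramified dihedral cusp forms over totally complex fields. We use no amplifier. Instead we write the automorphic form as an average of quadratic exponential sums, and control the average one place at a time by a Margulis inequality.
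\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The sup-norm problem asks how large an eigenfunction on an arithmetic manifold can be in terms of its eigenvalue. Power savings over the local bound are known in many settings, but the true exponent is known in very few.

For an $L^2$-normalized Hecke--Maass cusp form $\phi$ on the modular surface with spectral parameter $t$, Iwaniec--Sarnak \cite{IS} lowered the local exponent $1/2$ to
\begin{equation}
  \|\phi\|_\infty\ll t^{5/12+\ve},
\end{equation}
and conjectured $t^\ve$ on compact sets. On hyperbolic $3$-manifolds the local exponent is $1$, and the analogous conjecture is false. Rudnick--Sarnak \cite{RS} found arithmetic examples with
\begin{equation}\label{eq:RS}
  \|\phi\|_\infty\gg t^{1/2},
\end{equation}
and Lapid--Offen \cite{LO} computed the periods behind this growth over CM fields. The upper bound of Blomer--Harcos--Maga--Mili\'cevi\'c \cite{BHMM} has exponent $5/6$ at each place of a CM field, and is weaker for other totally complex fields.

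For the Eisenstein series of $SL_2(\bZ)$, Young \cite{Y} obtained the exponent $3/8$ on compact sets by amplification. Huang--Xu \cite{HX} proved, for $t\geq1$ and all $z=x+iy$, that
\begin{equation}\label{eq:HX}
  E(z,1/2+it)=y^{1/2+it}+\varphi(1/2+it)y^{1/2-it}+O(y^{-1/2}+t^{3/8+\ve}),
\end{equation}
and treated square-free levels. Blomer \cite{B} reached the exponent $1/3$ on compact sets through Epstein zeta functions, and Nordentoft \cite{N} made this bound uniform at the cost of a factor $y^{1/2}$. Blomer's theorem for quaternary forms also gives the sharp exponent $1/2$ on compact subsets of the Picard manifold; see Kelmer--Kontorovich--Lutsko \cite{KKL}. These arguments are tied to fields with one archimedean place, since only then is the Eisenstein series an Epstein zeta function.

Now let $F$ be any number field, with adele ring $\bA$. Let $G=GL_2$, let $P$ be the upper triangular subgroup, and let $\bK$ be the standard maximal compact subgroup of $G(\bA)$. Put $n(x)=\left(\begin{smallmatrix}1&x\\&1\end{smallmatrix}\right)$ and $a(y)=\left(\begin{smallmatrix}y&\\&1\end{smallmatrix}\right)$. We call a unitary character $\chi$ of $F^\times\bs\bA^\times$ \emph{unramified} if it is trivial on the maximal compact subgroup of $\bA^\times$. Then $\chi_v=|\cdot|_v^{it_v}$ for $v\mid\infty$, and we write
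\[
  T_v=2+|t_v|,\qquad T_\bR=\prod_{v\text{ real}}T_v,\qquad
  T_\bC=\prod_{v\text{ complex}}T_v,\qquad T=T_\bR T_\bC.
\]
With $\chi_s=\chi|\cdot|^s$, define
\[
  f_s\left(\left(\begin{smallmatrix}a&*\\&d\end{smallmatrix}\right)k\right)=\chi_s(a/d)\quad(k\in\bK),\qquad
  E(g,\chi,s)=\sum_{\gamma\in P(F)\bs G(F)}f_s(\gamma g),
\]
and let $E(g,\chi)$ be the value of the continuation at $s=1/2$. It is enough to consider $g=n(x)a(y)$. The constant term is then
\[
  E^0(g,\chi)=\chi(y)|y|^{1/2}+\varphi(\chi)\overline{\chi}(y)|y|^{1/2},\qquad |\varphi(\chi)|=1.
\]
The local bound is $T_\bR^{1/2}T_\bC$. Assing \cite{A} extended the amplification argument of \cite{Y,HX} to number fields. At level one and on a fundamental domain, his estimate reads
\begin{equation}\label{eq:Assing}
  E(g,\chi)-E^0(g,\chi)\ll T^\ve\big(T_\bR^{3/8}T_\bC^{3/4}+T_\bR^{3/16}T_\bC^{7/8}\big).
\end{equation}
Our main theorem improves \eqref{eq:Assing} for every number field.

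\begin{theorem}\label{thm:upper}
Let $F$ be a number field and $\chi$ an unramified character. For all $x\in\bA$, $y\in\bA^\times$ and $g=n(x)a(y)$, we have
\[
  E(g,\chi)=E^0(g,\chi)+O\big(|y|^{-1/2}+T_\bR^{1/3+\ve}\,T_\bC^{1/2+\ve}\big).
\]
\end{theorem}

Over CM fields this is the truth.

\begin{theorem}\label{thm:lower}
Let $F$ be a CM field with maximal totally real subfield $F_0$. There is a compact set $\mathcal C\subset G(\bA)$ with the following property. If $\chi=\chi_0\circ N_{F/F_0}$, where $\chi_0$ is an unramified character of $F_0$ with all $|t_v|\geq1$, then
\[
  \max_{g\in\mathcal C}|E(g,\chi)|\gg T^{1/2-\ve}.
\]
\end{theorem}

\begin{remark}
Take $\chi=|\cdot|^{it}$. For a CM field of degree $2r$ and any sufficiently small fixed $c>0$, the two theorems give
\[
  \sup_{|y|\geq c}|E(g,\chi)-E^0(g,\chi)|=|t|^{r/2+o(1)}\qquad(|t|\to\infty).
\]
This is the square root of the local bound $|t|^r$, and no passage to a subsequence is needed. For $F=\bQ$, Theorem \ref{thm:upper} replaces $3/8$ by $1/3$ in \eqref{eq:HX}.
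\end{remark}

We turn to the level aspect. Let $\fq$ be a square-free ideal and $\fv\mid\fq$. For $\fp\mid\fq$, let $\bK_0(\fp)\subset\bK_\fp$ be the subgroup of matrices that are upper triangular modulo $\fp$. Replace the spherical vector at $\fp$ by the vector whose restriction to $\bK_\fp$ is
\[
  1_{\bK_0(\fp)}\quad\text{if }\fp\mid\fv,\qquad\qquad
  (N\fp)^{-1/2}\,1_{\bK_\fp\smallsetminus\bK_0(\fp)}\quad\text{if }\fp\nmid\fv.
\]
Let $E_\fv(g,\chi)$ be the resulting Eisenstein series and $E_\fv^0(g,\chi)$ its constant term. For $F=\bQ$ these are, up to factors of modulus one, the series attached to the cusps of $\Gamma_0(q)$.

\begin{theorem}\label{thm:level}
In the setting of Theorem \ref{thm:upper}, we have
\[
  E_\fv(g,\chi)=E_\fv^0(g,\chi)+O\Big((N\fq)^{-1/2+\ve}\big(|y|^{-1/2}+T_\bR^{1/3+\ve}\,T_\bC^{1/2+\ve}\big)\Big).
\]
\end{theorem}

The method also reaches some cusp forms. Let $F$ be totally complex, and let $F'/F$ be an unramified quadratic extension with involution $\sigma$. Let $\chi\neq\chi^\sigma$ be an unramified character of $F'$. At $v\mid\infty$ we have $F'_v=\bC\times\bC$, and we write
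\[
  \chi_v(\xi_1,\xi_2)=|\xi_1|_v^{i(s_v+t_v)}|\xi_2|_v^{i(s_v-t_v)}.
\]
Define $T$ from the $t_v$ as before. The automorphic induction of $\chi$ is an everywhere unramified cuspidal representation of $G(\bA)$ \cite[\S12]{JL}. Let $\phi_\chi$ be its $L^2$-normalized spherical vector.

\begin{theorem}\label{thm:dihedral}
We have $\|\phi_\chi\|_\infty\ll T^{1/2+\ve}$.
\end{theorem}

This is the exponent of \eqref{eq:RS}. For dihedral forms over $\bQ$, Huang \cite{H} obtained the exponent $3/8$ by amplification.

The proof starts from Godement's integral, which expresses $E$ through sums of a test function over lattices in $F_\infty^2$. We choose the test function to be an average of wave packets with quadratic phase. At a complex place the packets are centered Gaussians. At a real place they are supported on the discs where the phase is quadratic, as in Weyl's method. The point is that in both cases each place supplies one real parameter which dilates a quadratic form in at most four variables. A Margulis inequality then gives square-root cancellation on average over that parameter. It holds for all lattices, so it can be applied to the places in turn, and no rationality of the archimedean data is required.

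Over $\bQ$, Blomer \cite{B} already combined a decomposition into Gaussians with G\"otze's mean value estimates \cite{G}, and used Titchmarsh's method for binary forms. The inequality we need is a variant of those of Eskin--Margulis--Mozes \cite{EMM} and Buterus--G\"otze--Hille--Margulis \cite{BGHM}.

\begin{remark}
We obtain nothing for general cusp forms. In particular, we do not prove the bound $t^{3/8+\ve}q^{-1/4+\ve}$ suggested in \cite{HX}. At real places the exponent $1/3$ is not expected to be optimal. Already over $\bQ$, the conjectured bound on compact sets contains the Lindel\"of hypothesis for imaginary quadratic fields.
\end{remark}

Implied constants may depend on the fields and on $\ve$, and the value of $\ve$ may change from line to line. Section \ref{sec:prelim} constructs the test function and reduces Theorem \ref{thm:upper} to a lattice sum. Section \ref{sec:theta} bounds quadratic exponential sums on average, and Section \ref{sec:count} contains the counting needed in the cusp. The four theorems are proved in Sections \ref{sec:upper}--\ref{sec:dihedral}.

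\section{Preliminaries}\label{sec:prelim}

Let $\cO$ be the ring of integers of $F$ and $\fd$ the different. The letter $v$ denotes an archimedean place, $n_v=[F_v:\bR]$, and $e(x)=e^{2\pi ix}$. We give $F_\infty=\prod_vF_v$ the inner product $\langle a,b\rangle=\sum_v\Re(a_v\overline{b_v})$, and similarly for $F_\infty^2$. A star denotes the dual lattice. For a tuple $X=(X_v)$ we put $\Nm X=\prod_v|X_v|^{n_v}$.

We use the classical bounds
\begin{equation}\label{eq:L1}
  L(1,\omega)^{-1}\ll T^\ve,\qquad L(1,\omega)\ll T^\ve
\end{equation}
for unitary Hecke characters $\omega$ of a fixed field, with bounded conductor and archimedean parameters $O(T)$. The second bound requires $s=1$ to be at distance $\gg1$ from a possible pole. The first is the usual consequence of the zero-free region; see \cite[Chapter 5]{IK}.

\subsection{Ideal lattices}

An \emph{ideal lattice} is a set $I=a_0\fa\subset F_\infty$, with $a_0\in F_\infty^\times$ and $\fa$ a fractional ideal. Its dual is the complex conjugate of an ideal lattice. For a tuple $X$ of positive numbers, put
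\[
  \Omega_X(u)=\prod_v(1+|u_v|/X_v)^{-4}\qquad(u\in F_\infty).
\]

\begin{lemma}\label{lem:ideal}
Let $I$ be an ideal lattice or the dual of one. Uniformly in $X$ and $u$,
\[
  \sum_{0\neq\xi\in I}\Omega_X(\xi)\ll\frac{\Nm X}{\cov I},\qquad
  \sum_{\xi\in I}\Omega_X(\xi-u)\ll1+\frac{\Nm X}{\cov I}.
\]
\end{lemma}

\begin{proof}
Every nonzero $\xi\in I$ has $\Nm\xi\gg\cov I$. Hence the box $|\xi_v|\leq X_v$ contains no nonzero point of $I$ if $\Nm X/\cov I$ is small. In general, any translate of the box can be cut into $O(1+\Nm X/\cov I)$ pieces, each with at most one point. The lemma follows by dyadic decomposition at each place.
\end{proof}

\begin{definition}
A lattice $\cL\subset F_\infty^2$ has \emph{type $(A,B)$} if
\[
  I_1=\{\xi_1:(\xi_1,\xi_2)\in\cL\text{ for some }\xi_2\}\quad\text{and}\quad I_2=\{\xi_2:(0,\xi_2)\in\cL\}
\]
are ideal lattices of covolumes $A$ and $B$. In this case $\cov\cL=AB$.
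\end{definition}

\subsection{The test function}

Put
\begin{equation}\label{eq:z}
  z_v=\exp\big(\pm i(\pi/2-1/T_v)\big),
\end{equation}
with the sign of $t_v$. Thus $\Re z_v\asymp1/T_v$ and $|\Im z_v|\asymp1$. Fix a smooth $w\geq0$ supported in $[1/2,2]$, with $w(\beta)=w(1/\beta)$ and $\int w(\beta)\,d\beta/\beta=1$. For $\xi\in F_v^2$, define
\begin{equation}\label{eq:Phi}
  \Phi_v(\xi)=T_v^{(1-n_v)/2}\int_0^\infty\exp(-\pi n_v\beta z_v|\xi|^2)\,\beta^{n_v(1/2+it_v)}w(\beta)\frac{d\beta}{\beta},
\end{equation}
and let $\Phi_\infty=\prod_v\Phi_v$. By Stirling's formula,
\begin{equation}\label{eq:Z}
\begin{split}
  &\Big|\int_{F_v^\times}\Phi_v(0,h)|h|_v^{1+2it_v}d^\times h\Big|\\
  &\qquad\asymp T_v^{(1-n_v)/2}\,\big|\Gamma(n_v(\tfrac12+it_v))\big|\,e^{n_v|t_v|(\pi/2-1/T_v)}\asymp1.
\end{split}
\end{equation}

Let $\psi$ be the standard character of $F\bs\bA$. We use the Fourier transform $\widehat\Phi(\eta)=\int\Phi(\xi)\psi(\xi_1\eta_2-\xi_2\eta_1)\,d\xi$ with self-dual measure. It sends $\exp(-\pi n_vz|\xi|^2)$ to $z^{-n_v}\exp(-\pi n_v|\eta|^2/z)$. The substitution $\beta\mapsto1/\beta$ therefore gives
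\begin{equation}\label{eq:dual}
  \widehat\Phi_v=z_v^{-n_v}\,\overline{\Phi_v}.
\end{equation}

\subsection{Eisenstein series and a first reduction}

For a Schwartz--Bruhat function $\Phi$ on $\bA^2$ and $\Re s>1$, set
\begin{equation}\label{eq:Godement}
  E_\Phi(g,s)=\chi_s(\det g)\int_{F^\times\bs\bA^\times}\sum_{0\neq\xi\in F^2}\Phi(h\xi g)\,\chi_s(h)^2\,d^\times h.
\end{equation}
This is the Eisenstein series of the section $\chi_s(\det g)\int_{\bA^\times}\Phi((0,h)g)\chi_s(h)^2d^\times h$. Take $\Phi=\Phi_\infty\otimes1_{\widehat\cO^2}$. Since $\Phi$ is $\bK$-invariant,
\[
  E_\Phi(g,s)=Z(s)L(2s,\chi^2)E(g,\chi,s),
\]
where $Z(s)$ is the archimedean integral. By \eqref{eq:Z}, $|Z(1/2)|\asymp1$.

Let $g=n(x)a(y)$, so that $\xi g=(\xi_1y,\xi_1x+\xi_2)$. Poisson summation in the range $|h^2y|<1$, followed by $h\mapsto(hy)^{-1}$, shows that $E_\Phi(g,s)$ equals
\[
  \int_{|h^2y|\geq1}\Big(\chi(h^2y)|h^2y|^{s}\sum_{\xi\neq0}\Phi(h\xi g)+\overline\chi(h^2y)|h^2y|^{1-s}\sum_{\xi\neq0}\widehat\Phi(h\xi g)\Big)d^\times h
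\]
plus polar terms. The polar terms are regular at $s=1/2$. They do not depend on $x$, and neither do the terms with $\xi_1=0$. As $E^0$ is the average of $E$ over $x\in F\bs\bA$, all these terms cancel in $E-E^0$.

For fixed $h$, the finite part of $\Phi$ restricts the archimedean component of $h\xi g$ to a lattice of type $(A,B)$, where
\begin{equation}\label{eq:AB}
  A\asymp|hy|,\qquad B\asymp|h|.
\end{equation}
The same is true of the finite part of $\widehat\Phi$, which is a constant multiple of the indicator function of $(\fd^{-1}\widehat\cO)^2$. For $\cL$ of type $(A,B)$, put
\[
  S(\cL)=(AB)^{1/2}\Big|\sum_{\xi\in\cL,\ \xi_1\neq0}\Phi_\infty(\xi)\Big|.
\]
By \eqref{eq:L1} and \eqref{eq:dual}, we obtain
\begin{equation}\label{eq:reduction}
  E(g,\chi)-E^0(g,\chi)\ll T^\ve\int_{|h^2y|\geq1}\sup_\cL S(\cL)\,d^\times h,
\end{equation}
where $\cL$ runs over the lattices satisfying \eqref{eq:AB}. (If $\chi^2=1$, then $E(g,\chi)=0$.) When $|y|\gg1$, these lattices satisfy
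\begin{equation}\label{eq:range}
  B\ll A,\qquad AB\gg1,\qquad\text{and hence}\quad A\gg1.
\end{equation}
Write $\cW=T_\bR^{1/3}T_\bC^{1/2}$. Our task is to prove the following estimate.

\begin{proposition}\label{prop:main}
If $\cL$ has type $(A,B)$ and \eqref{eq:range} holds, then $S(\cL)\ll\cW T^\ve$.
\end{proposition}

We record a trivial bound. Let $Y=(T_v^{1/2})_v$, so that $\Nm Y\leq T$. We have $\Phi_\infty(\xi)\ll\Omega_Y(\xi_1)^2\Omega_Y(\xi_2)$, and $\Omega_Y(\xi_1)\ll T/A$ for $0\neq\xi_1\in I_1$. Under \eqref{eq:range}, Lemma \ref{lem:ideal} gives
\begin{equation}\label{eq:trivial}
  S(\cL)\ll(AB)^{1/2}(T/A)^2(1+T/B)\ll T^3/A.
\end{equation}
In proving the proposition, we may therefore assume that $T$ is large.

\subsection{Wave packets}\label{sub:packets}

\begin{definition}
Let $V=\prod_vV_v$ be $F_\infty$ or $F_\infty^2$. A \emph{packet} on $V$ with scale $M=(M_v)$, center $p$ and Hessian $H=(H_v)$ is a function
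\[
  \Psi(\xi)=\prod_vu_v\Big(\frac{\xi_v-p_v}{M_v}\Big)\,e\Big(\frac12\langle H_v\xi_v,\xi_v\rangle+\langle\ell_v,\xi_v\rangle\Big).
\]
Here $H_v$ is a symmetric $\bR$-linear operator on $V_v$, the vector $\ell_v$ is arbitrary, and $u_v$ lies in a fixed bounded subset of the Schwartz space of $V_v$.
\end{definition}

Let $\Sigma$ be the set of real places with $T_v\geq T^\ve$, and put
\[
  M_v=T_v^{1/6}\quad(v\in\Sigma),\qquad M_v=T_v^{1/2}\quad(v\notin\Sigma),\qquad\bM=\Nm M.
\]
We choose a center $p$ and a Hessian $H_v=b_vJ_v$ on $F_\infty^2$ at random, independently at the different places.
\begin{itemize}
\item If $v\notin\Sigma$, take $\beta$ uniformly in $[1/2,2]$, and put $p_v=0$, $b_v=-n_v\beta\Im z_v$, $J_v=1$.
\item If $v\in\Sigma$, take $p_v=\rho(\cos\theta,\sin\theta)$ uniformly in the annulus $10^{-2}\leq\rho/T_v^{1/2}\leq10^2$, and put
\[
  b_v=\frac{t_v}{\pi\rho^2},\qquad J_v=\begin{pmatrix}\cos2\theta&\sin2\theta\\\sin2\theta&-\cos2\theta\end{pmatrix}.
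\]
\end{itemize}
We write $\bE$ for the expectation. In both cases $J_v$ is orthogonal and independent of $b_v$. Moreover $|b_v|\asymp1$, and $b_v$ has density $\asymp1$ on an interval of length $\asymp1$.

Let $c_v$ be the lower right entry of $H_v$. Thus $c_v=b_v$ for $v\notin\Sigma$, and $c_v=-b_v\cos2\theta$ for $v\in\Sigma$. Since $(b^2-u^2)^{-1/2}$ has bounded integral over $b\asymp1$, $b>|u|$, we see that
\begin{equation}\label{eq:c}
  c_v\ll1,\qquad c_v\text{ has bounded density},\qquad\bE\,(\Nm c)^{-1/2}\ll1.
\end{equation}

\begin{lemma}\label{lem:packets}
There are packets $\Psi$ with scale $M$, center $p$ and Hessian $H$, and a number $\kappa\ll\cW T^{O(\ve)}/\bM$, such that
\[
  \Phi_\infty(\xi)=\kappa\,\bE\,\Psi(\xi)+O\big(T^{-10}\Omega_Y(\xi_1)\Omega_Y(\xi_2)\big).
\]
\end{lemma}

\begin{proof}
For $v\notin\Sigma$, formula \eqref{eq:Phi} already expresses $\Phi_v$ as $T_v^{(1-n_v)/2}$ times an average of packets.

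Let $v\in\Sigma$. Substituting $u=\beta|\xi|^2$, we get $\Phi_v(\xi)=|\xi|^{-2it_v}U(|\xi|^2)$, where
\[
  (r\partial_r)^jU(r)=r^{it_v}\int e^{-\pi z_vr\beta}\beta^{it_v}w_j(\beta)\,d\beta
\]
for fixed smooth functions $w_j$ supported in $[1/2,2]$. The amplitude $e^{-\pi r\beta\Re z_v}w_j(\beta)$ has bounded derivatives. The phase $t_v\log\beta-\pi r\beta\Im z_v$ has second derivative of size $T_v$. Hence $(r\partial_r)^jU\ll_jT_v^{-1/2}$. If $r/T_v\notin[10^{-2},10^2]$, the first derivative of the phase is $\gg T_v+r$, and so $U(r)\ll_N(T_v+r)^{-N}$. As $T_v\geq T^\ve$, we may cut $\Phi_v$ off smoothly to $|\xi|^2/T_v\in[1/200,200]$, within the stated error. Call the result $\Phi_v^\flat$.

Fix a smooth compactly supported $\varrho$ on $\bR^2$ with integral $1$. Then
\[
  \Phi_v^\flat(\xi)=M_v^{-2}\int\Phi_v^\flat(\xi)\,\varrho\Big(\frac{\xi-p_v}{M_v}\Big)dp_v,
\]
where $p_v$ runs over the annulus above. The phase $-(t_v/\pi)\log|\xi|$ has Hessian $b_vJ_v$ at $p_v$. Its derivatives of order $j\geq3$ are $O(T_v^{1-j/2})=O(M_v^{-j})$. By Taylor's formula, the integrand is $T_v^{-1/2}$ times a packet. The annulus has area $\asymp T_v$, so $\Phi_v^\flat$ is $T_v^{1/6}$ times an average of packets.

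We may thus take $\kappa=T_\bC^{-1/2}\prod_{v\in\Sigma}T_v^{1/6}$, and then $\kappa\bM\leq\cW T^{O(\ve)}$.
\end{proof}

\section{An upper bound for theta sums}\label{sec:theta}

For a lattice $\cL$ in $V=F_\infty$ or $F_\infty^2$, define
\[
  \cN(\cL;X,H)=\#\{(\xi,\eta)\in\cL\times\cL^*:|\xi_v|\leq X_v,\ |\eta_v-H_v\xi_v|\leq X_v^{-1}\text{ for all }v\}.
\]
Any translate of a bounded dilate of this region contains $O(\cN(\cL;X,H))$ lattice points. To see this, cover it by translates of half the region and take differences. The next lemma is the usual Weyl differencing bound; compare \cite{G,MW}.

\begin{lemma}\label{lem:Weyl}
Let $\Psi$ be a packet on $V$ with scale $M$ and Hessian $H$. For any $\xi_0\in V$,
\[
  \Big|\sum_{\xi\in\cL+\xi_0}\Psi(\xi)\Big|^2\ll\frac{\prod_vM_v^{\dim_\bR V_v}}{\cov\cL}\,\cN(\cL;M,H).
\]
\end{lemma}

\begin{proof}
The left side is $\sum_{\xi\in\cL}\sum_{\xi'\in\cL+\xi_0}\Psi(\xi'+\xi)\overline{\Psi(\xi')}$. The phase of the inner sum is $\langle H\xi,\xi'\rangle$ plus a constant. By Poisson summation, the inner sum is
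\[
  \ll_N\frac{\prod_vM_v^{\dim_\bR V_v}}{\cov\cL}\sum_{\eta\in\cL^*}\prod_v\Big(1+\frac{|\xi_v|}{M_v}+M_v|\eta_v-H_v\xi_v|\Big)^{-N}.
\]
Now cover $V\times V$ by translates of the region defining $\cN$.
\end{proof}

For a lattice $\Lambda\subset\bR^m$ of covolume $1$, let $\alpha_i(\Lambda)$ be the maximum of $1/\cov\Delta$ over the subgroups $\Delta\subset\Lambda$ of rank $i$. Thus $\alpha_0=\alpha_m=1$. Put $\alpha=\max_i\alpha_i$. By Minkowski's second theorem,
\begin{equation}\label{eq:Mink}
  \#\{\lambda\in\Lambda:|\lambda|\leq1\}\asymp\alpha(\Lambda).
\end{equation}

Suppose that $\bR^m=\bR^d\oplus\bR^d\oplus\bR^{m-2d}$ and that $J$ is an orthogonal operator on $\bR^d$. Define
\[
  g_{R,b}(\xi,\eta,u)=\big(\xi/R,\ R(\eta-bJ\xi),\ u\big).
\]
These maps satisfy
\begin{equation}\label{eq:compose}
  g_{R,b'}\,g_{R',b}=g_{RR',\,b+b'/R'^2}.
\end{equation}
The proof of the following lemma uses the system of inequalities of \cite[\S5]{EMM}; see also \cite{BGHM}. We give it in full, because we need the third summand and the borderline case $d=4$.

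\begin{lemma}\label{lem:Margulis}
Let $d\leq4$ and $C>0$. For all $R\geq1$ and all $\Lambda$ of covolume $1$,
\[
  \int_{-C}^C\alpha(g_{R,b}\Lambda)^{1/2}\,db\ll_{m,C,\ve}R^\ve\alpha(\Lambda)^{1/2}.
\]
\end{lemma}

\begin{proof}
An orthogonal change of the variable $\xi$ makes $J=1$. Then $g_{R,b}$ lies in the image of $SL_2(\bR)$, acting by $d$ copies of the standard representation and a trivial one. The constants $C_1,C_2\geq1$ below depend only on $m$.

We first show that, for nonzero $\omega\in\bigwedge^i\bR^m$,
\begin{equation}\label{eq:vector}
  \int_0^1\|g_{R,b}\omega\|^{-1/2}db\leq C_1\|\omega\|^{-1/2}.
\end{equation}
For $\ell=(\ell_1,\ell_2)\in\bC^2$ we have $\|g_{R,b}\ell\|^2=|\ell_1|^2/R^2+R^2|\ell_2-b\ell_1|^2$. The integral of $\|g_{R,b}\ell\|^{-2}$ over $[0,1]$ is at most $\pi/|\ell_1|^2$. It is also at most $4/|\ell_2|^2$ if $|\ell_2|>2|\ell_1|$. Hence it is always $O(\|\ell\|^{-2})$.

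The weights of $SL_2$ on $\bigwedge^i\bR^m$ are at most $d\leq4$. So this representation is a sum of spaces $\operatorname{Sym}^k$ with $k\leq4$. Keeping only the largest component of $\omega$, we may suppose that $\omega$ is a binary form of degree $k\leq4$. Factor it over $\bC$ into $k$ linear forms. The norm of such a product is comparable to the product of the norms. H\"older's inequality, with exponent $4$ for each factor, now gives \eqref{eq:vector}.

Next fix $R_0\geq2$. Let $Q$ bound the norms of $g_{R_0,b}^{\pm1}$ on all exterior powers, for $0\leq b\leq1$. Put $f_i=\alpha_i^{1/2}$. Let $0<i<m$, and let $\Delta$ attain $\alpha_i(\Lambda)$. Suppose first that every other primitive subgroup of rank $i$ has covolume greater than $Q^2\cov\Delta$. Then $g_{R_0,b}\Delta$ attains $\alpha_i(g_{R_0,b}\Lambda)$, and \eqref{eq:vector} gives
\[
  \int_0^1f_i(g_{R_0,b}\Lambda)\,db\leq C_1f_i(\Lambda).
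\]
Otherwise some other primitive $\Delta'$ of rank $i$ has $\cov\Delta'\leq Q^2\cov\Delta$. We use the inequality $\cov(\Delta\cap\Delta')\cov(\Delta+\Delta')\leq\cov\Delta\,\cov\Delta'$ of \cite[Lemma 5.6]{EMM}. It gives $\alpha_i^2\leq Q^2\alpha_{i-j}\alpha_{i+j}$ at $\Lambda$ for some $j\geq1$, and so
\[
  f_i(g_{R_0,b}\Lambda)\leq Q\big(f_{i-j}(\Lambda)f_{i+j}(\Lambda)\big)^{1/2}.
\]
Put $f=\sum_{i=0}^m\delta^{i(m-i)}f_i$ with $\delta=1/(mQ)$. Then $\delta^{i(m-i)}(f_{i-j}f_{i+j})^{1/2}\leq\delta^{j^2}f$. Summing over $i$, we get
\begin{equation}\label{eq:step}
  \int_0^1f(g_{R_0,b}\Lambda)\,db\leq(C_1+1)f(\Lambda).
\end{equation}

Finally, let $S_k=\sup_\Lambda f(\Lambda)^{-1}\int_0^1f(g_{R_0^k,b}\Lambda)\,db$. By \eqref{eq:compose} and \eqref{eq:step},
\begin{align*}
  \int_0^1f(g_{R_0^{k+1},b}\Lambda)\,db
  &\leq\int_{-1}^1\int_0^1f(g_{R_0,b'}\,g_{R_0^k,b}\Lambda)\,db'\,db\\
  &\leq(C_1+1)S_k\big(f(\Lambda)+f(g_{1,-1}\Lambda)\big)\leq C_2S_kf(\Lambda).
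\end{align*}
Hence $S_k\ll C_2^k$. Since $C_2$ does not depend on $R_0$, we can choose $R_0$ with $R_0^\ve\geq C_2$. For this $R_0$ we have $f\asymp\alpha^{1/2}$. Composing with bounded elements $g_{R',0}$ and $g_{1,b}$ gives the lemma for all $R$ and $C$.
\end{proof}

Now let $V=F_\infty^2$, and fix orthogonal operators $J_v$ on $V_v$. For tuples $X$ and $b$, let $g_{X,b}$ act on $V\times V$ by $g_{X_v,b_v}$ at the place $v$.

\begin{lemma}\label{lem:scales}
Let the $b_v$ be independent, each with density $\asymp1$ on an interval of length $\asymp1$. Suppose that $1\leq X_v\leq M_v\leq T$. For every lattice $\Lambda\subset V\times V$ of covolume $1$,
\[
  \bE\,\alpha(g_{M,b}\Lambda)^{1/2}\ll T^\ve\,\bE\,\alpha(g_{X,b}\Lambda)^{1/2}.
\]
\end{lemma}

\begin{proof}
The maps at different places commute. So it suffices to replace $M_v$ by $X_v$ at one place, with all other variables fixed. Cut the range of $b_v$ into equal intervals of length $\asymp X_v^{-2}$. If $b$ and $b_0$ lie in the same interval, then
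\[
  g_{M_v,b}=g_{M_v/X_v,\,X_v^2(b-b_0)}\,g_{X_v,b_0},\qquad X_v^2(b-b_0)\ll1.
\]
Apply Lemma \ref{lem:Margulis}, with $d=2n_v\leq4$, to the average over $b$. Then average over $b_0$ and sum over the intervals.
\end{proof}

\section{Counting lattice points}\label{sec:count}

Lemma \ref{lem:scales} allows us to pass from $M$ to any smaller scale. On compact sets a crude count at that scale would be enough. In the cusp the lattices are skew, and we need the two lemmas of this section. Here $H$ and $c$ are as in \S\ref{sub:packets}.

\begin{lemma}\label{lem:row}
If $\cL$ has type $(A,B)$ and $\Nm X\asymp A$, then $\cN(\cL;X,H)\ll\cN(I_2;X,c)$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:ideal}, there are $O(1)$ choices of $\xi_1$. Taking differences and doubling the region, we may suppose that $\xi_1=0$. Then $\xi_2\in I_2$, $\eta_2\in I_2^*$, and the second coordinate of $H\xi$ is $c\xi_2$. So there are $O(\cN(I_2;X,c))$ choices of $(\xi_2,\eta_2)$. Once these are fixed, $\eta_1$ lies in a coset of $I_1^*$ and in a box with sides $O(X_v^{-1})$. This leaves $O(1+A/\Nm X)=O(1)$ choices.
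\end{proof}

\begin{lemma}\label{lem:count}
Let $I$ be an ideal lattice of covolume $B$, and let $1\leq X_v\leq T$. Then
\[
  \cN(I;X,c)\ll1+\frac{B}{\Nm X}+\frac{1}{B\,\Nm X\,\Nm c}+\cN^\sharp,\qquad\text{where}\quad\bE\,\cN^\sharp\ll T^\ve.
\]
\end{lemma}

\begin{proof}
The pairs with $\xi=0$ have $|\eta_v|\leq1/X_v$. The pairs with $\eta=0$ have $|\xi_v|\leq1/(X_v|c_v|)$. By Lemma \ref{lem:ideal}, these account for the first three terms. Let $\cN^\sharp$ count the pairs with $\xi\neq0$ and $\eta\neq0$.

Consider such a pair which is counted for some value of $c$, and put $k=(\xi_v\overline{\eta_v}/n_v)_v$. Write $I=a_0\fa$ and $\xi=a_0\mu$. For $\lambda\in\mu^{-1}\fa$ we have $\operatorname{tr}(\lambda k)=\langle\lambda\xi,\eta\rangle\in\bZ$. Hence $0\neq k\in\fd^{-1}$, and the integral ideal $\mu\fa^{-1}$ divides $k\fd$. Also $n_vk_v=c_v|\xi_v|^2+O(1)$ with $c_v$ real, so
\begin{equation}\label{eq:k}
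  \Im k_v\ll1,\qquad1+|k_v|\ll1+X_v|\xi_v|\ll T^2.
\end{equation}
By \eqref{eq:c} and \eqref{eq:k}, the probability that the pair is counted is
\[
  \ll\prod_v(1+X_v|\xi_v|)^{-1}\ll\prod_v(1+|k_v|)^{-1}.
\]

Fix $k$. The divisor bound leaves $O(T^\ve)$ choices for the ideal $\mu\fa^{-1}$, which determines $\xi$ up to a unit. From $\Nm k\gg1$, $\eta_v\ll T$ and $|\xi_v|\leq T$ we get $T^{-O(1)}\ll|\xi_v|\leq T$. So there are $O(T^\ve)$ choices for the unit. Finally, $\xi$ and $k$ determine $\eta$. It follows that
\[
  \bE\,\cN^\sharp\ll T^\ve\sum_k\prod_v(1+|k_v|)^{-1},
\]
where $k\in\fd^{-1}$ satisfies \eqref{eq:k}. Each unit box contains $O(1)$ points of $\fd^{-1}$, and each $k_v$ is within $O(1)$ of the real axis. The sum is therefore bounded by a power of $\log T$.
\end{proof}

\section{Proof of Theorem \ref{thm:upper}}\label{sec:upper}

\begin{proof}[Proof of Proposition \ref{prop:main}]
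The error term in Lemma \ref{lem:packets} contributes
\[
  \ll T^{-10}(AB)^{1/2}(T/A)(1+T/B)\ll1
\]
to $S(\cL)$. So it suffices to prove that
\begin{equation}\label{eq:goal}
  \bE\,\Big|\sum_{\xi\in\cL,\ \xi_1\neq0}\Psi(\xi)\Big|\ll\frac{\bM\,T^\ve}{(AB)^{1/2}}.
\end{equation}

Suppose first that $A\leq\bM$. Choose $X_v=M_v^\lambda$ with $0\leq\lambda\leq1$ and $\Nm X=\max(A,1)\asymp A$. By \eqref{eq:Mink}, we have $\cN(\cL;X,H)\asymp\alpha(g_{X,b}(\cL\times\cL^*))$, and likewise at scale $M$. We apply Lemma \ref{lem:scales} for each fixed value of the $J_v$, and then Lemmas \ref{lem:row} and \ref{lem:count}. By \eqref{eq:range} and \eqref{eq:c},
\begin{align*}
  \bE\,\cN(\cL;M,H)^{1/2}&\ll T^\ve\,\bE\,\cN(I_2;X,c)^{1/2}\\
  &\ll T^\ve\,\bE\Big(1+\frac BA+\frac1{AB\,\Nm c}+\cN^\sharp\Big)^{1/2}\ll T^\ve.
\end{align*}
Lemma \ref{lem:Weyl} now gives the bound \eqref{eq:goal} for the sum over all of $\cL$. It remains to remove the terms with $\xi_1=0$. They form the sum over $I_2$ of a packet on $F_\infty$ with Hessian $c$. Since $B\ll\bM$ and $B\bM\gg1$, Lemmas \ref{lem:Weyl} and \ref{lem:count} bound their contribution by $(\bM/B)^{1/2}T^\ve$. This is acceptable because $A\leq\bM$.

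Suppose now that $A>\bM$. For fixed $\xi_1$, the variable $\xi_2$ runs over a coset of $I_2$. Write $p=(p_1,p_2)$ with $p_j\in F_\infty$. Then $\Psi(\xi_1,\cdot)$ is $\Omega_M(\xi_1-p_1)$ times a packet on $F_\infty$ with Hessian $c$. Put
\[
  R=\sum_{0\neq\xi_1\in I_1}\Omega_M(\xi_1-p_1).
\]
Lemma \ref{lem:ideal} gives $R\ll1$. The quantities $1$, $B/\bM$ and $1/(B\bM)$ are all $O(A/\bM)$. By Lemmas \ref{lem:Weyl} and \ref{lem:count},
\begin{equation}\label{eq:rows}
  \sum_{\xi\in\cL,\ \xi_1\neq0}\Psi(\xi)\ll\Big(\frac{\bM}{B}\Big)^{1/2}R\,\Big(\frac{A}{\bM\,\Nm c}+\cN^\sharp\Big)^{1/2}.
\end{equation}
For $v\in\Sigma$ we have $|c_v|\asymp\big||p_{1,v}|-|p_{2,v}|\big|/Y_v$. So the integral of $|c_v|^{-1/2}$ over $p_{2,v}$ is $O(Y_v)$, uniformly in $p_{1,v}$. Integrating next over $p_{1,v}\ll Y_v$, we obtain
\[
  \bE\Big[\Big(1+\frac{|\xi_{1,v}-p_{1,v}|}{M_v}\Big)^{-4}|c_v|^{-n_v/2}\Big]\ll\Big(\frac{M_v}{Y_v}\Big)^{n_v}\Big(1+\frac{|\xi_{1,v}|}{Y_v}\Big)^{-4}.
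\]
This also holds for $v\notin\Sigma$, where $p_v=0$, $M_v=Y_v$ and $|c_v|\asymp1$. By independence and Lemma \ref{lem:ideal},
\[
  \bE\big[R\,(\Nm c)^{-1/2}\big]\ll\frac{\bM}{\Nm Y}\sum_{0\neq\xi_1\in I_1}\Omega_Y(\xi_1)\ll\frac\bM A.
\]
In particular $\bE R^2\ll\bE R\ll\bM/A$, and the Cauchy--Schwarz inequality gives
\[
  \bE\big[R\,(\cN^\sharp)^{1/2}\big]\ll(\bM/A)^{1/2}T^\ve.
\]
Inserting the last two bounds in \eqref{eq:rows} proves \eqref{eq:goal}.
\end{proof}

We can now prove the theorem. The height of $g=n(x)a(y)$ is $|y|=|\det g|/\|(0,1)g\|^2$, where $\|\cdot\|$ is the standard $\bK$-invariant adelic norm. By reduction theory, there is $c_F>0$ such that every orbit $G(F)g$ contains a point of height at least $c_F$.

If $|y|\geq c_F$, then \eqref{eq:range} holds throughout \eqref{eq:reduction}. The group of idele classes of norm one is compact. So Proposition \ref{prop:main} and \eqref{eq:trivial} give
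\[
  E(g,\chi)-E^0(g,\chi)\ll T^\ve\int_{A\gg1}\min\Big(\cW,\frac{T^3}{A}\Big)\frac{dA}{A}\ll\cW T^\ve.
\]

If $|y|<c_F$, choose $\gamma\in G(F)$ so that $\gamma g$ has height at least $c_F$. The group $P(F)$ preserves heights, so the lower left entry of $\gamma$ is nonzero. The product formula gives $\|(0,1)\gamma g\|\geq|y|$. Hence $\gamma g$ has height at most $1/|y|$. By the first case,
\[
  E(g,\chi)=E(\gamma g,\chi)\ll|y|^{-1/2}+\cW T^\ve.
\]
Since $E^0(g,\chi)\ll1$ in this range, Theorem \ref{thm:upper} follows. \qed

\section{Proof of Theorem \ref{thm:lower}}\label{sec:lower}

We compute a period of $E$ over a definite quaternion algebra. Identities of this kind for imaginary quadratic fields go back to Elstrodt--Grunewald--Mennicke \cite{EGM}. For their use in lower bounds, see \cite{RS,B}.

Fix a prime $\fp$ of $F_0$ that is inert in $F$. Let $D$ be the quaternion algebra over $F_0$ ramified at all infinite places, at $\fp$ if $[F_0:\bQ]$ is odd, and nowhere else. Then $F$ embeds in $D$. We identify $D$ with $F^2$ as a left vector space. Right multiplication embeds $D^\times$ in $G(F)$, and the determinant restricts to the reduced norm. Let $\mathfrak O$ be a maximal order containing $\cO$. Let $\bA_0$ be the adele ring of $F_0$, and let $\varkappa$ be the quadratic character of $F/F_0$.

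Since $\varkappa(\fp)=-1$, we can choose $j\in\{0,1\}$ so that $\omega=\chi_0^2\varkappa^j$ satisfies
\begin{equation}\label{eq:omega}
  |1-\omega(\fp)|\geq1.
\end{equation}
Let $S$ be the set of finite places where $\omega$ ramifies. It is one of two fixed sets, and $\fp\notin S$. Define $\Phi$ on $D\otimes\bA_0=\bA^2$ as a product of local functions. These are $\exp(-2\pi\nrd)$ at the infinite places, $\varkappa(\nrd)1_{\mathfrak O_\fq^\times}$ at $\fq\in S$, and $1_{\mathfrak O_\fq}$ at the other primes $\fq$.

We first relate $E_\Phi$ to the spherical series. The lattice $\mathfrak O$ is locally free over $\cO$, and $\nrd$ is a positive Hermitian form at each infinite place. So outside $S$, the function $\Phi$ is a fixed translate of the standard spherical function. At a place above $S$, the local section at $s=1/2$ has fixed level, and it depends continuously on the point $\chi(\varpi)$ of the unit circle. The unitary principal series is irreducible. Hence its vectors of that level are spanned by the averages, over the level subgroup, of finitely many translates of the spherical vector. This spanning property is open in $\chi(\varpi)$. By compactness, there are finitely many fixed $g_i\in G(\bA)$, and coefficients $\lambda_i\ll1$, such that
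\begin{equation}\label{eq:translates}
  E_\Phi(g,1/2)=\Gamma_\infty(1/2)\,L_F(1,\chi^2)\sum_i\lambda_iE(gg_i,\chi).
\end{equation}
Here $\Gamma_\infty(s)=\prod_v\int_0^\infty e^{-2\pi\rho^2}\rho^{4(s+it_v)}d\rho/\rho$.

Next we integrate over the compact quotient $[D^\times]=\bA_0^\times D^\times\bs(D\otimes\bA_0)^\times$. For $h\in\bA^\times$ and $u\in(D\otimes\bA_0)^\times$, we have
\[
  \chi_s(\det u)\,\chi_s(h)^2\,\varkappa^j(\nrd u)=\omega(\nrd hu)\,|\nrd hu|^{2s},
\]
where the absolute value is that of $\bA_0$. Insert \eqref{eq:Godement}, with $\Re s>1$. The sum over $\xi\in D^\times$, the integral over $F_0^\times\bs\bA_0^\times$ and the integral over $[D^\times]$ unfold to an integral over $(D\otimes\bA_0)^\times$. This integral is independent of the remaining variable $h$, which runs over the compact group $F^\times\bA_0^\times\bs\bA^\times$. Thus, for a constant $C>0$,
\[
  \int_{[D^\times]}E_\Phi(u,s)\varkappa^j(\nrd u)\,du=C\int_{(D\otimes\bA_0)^\times}\Phi(u)\,\omega(\nrd u)|\nrd u|^{2s}d^\times u.
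\]
The right side is a Godement--Jacquet integral \cite{GJ}. Up to fixed constants, its local factors are as follows. The infinite places give $\Gamma_\infty(s)$, and the primes in $S$ give $1$. Every other prime $\fq$ where $D$ splits gives $L_\fq(2s,\omega)L_\fq(2s-1,\omega)$. If $D$ ramifies at $\fp$, the factor there is $L_\fp(2s,\omega)$. We continue to $s=1/2$ and use \eqref{eq:omega}, obtaining
\[
  \Big|\int_{[D^\times]}E_\Phi(u,1/2)\varkappa^j(\nrd u)\,du\Big|\gg|\Gamma_\infty(1/2)\,L(1,\omega)\,L(0,\omega)|.
\]
As all $|t_v|\geq1$, the functional equation gives $|L(0,\omega)|\asymp T^{1/2}|L(1,\overline\omega)|$. Comparing with \eqref{eq:translates} and using \eqref{eq:L1}, we find that
\[
  |E(ug_i,\chi)|\gg T^{1/2-\ve}
\]
for some $i$ and some $u$ in a fixed compact set covering $[D^\times]$. \qed

\section{Proof of Theorem \ref{thm:level}}\label{sec:level}

As in \cite{HX}, we reduce to level one. Let $\fp\mid\fq$, with uniformizer $\varpi$. Let $f$ be the spherical vector at $\fp$, and put
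\[
  f'(g)=f(g\,a(\varpi^{-1})),\qquad\lambda=\chi(\varpi)^{-1}(N\fp)^{1/2}.
\]
The function $f'$ equals $\lambda$ on $\bK_0(\fp)$ and $\lambda^{-1}$ on the rest of $\bK_\fp$. So the two local vectors in the definition of $E_\fv$ are
\[
  \frac{f'-\lambda^{-1}f}{\lambda-\lambda^{-1}}\qquad\text{and}\qquad(N\fp)^{-1/2}\,\frac{\lambda f-f'}{\lambda-\lambda^{-1}}.
\]
In each case the absolute values of the two coefficients have sum at most $4(N\fp)^{-1/2}$. Let $\varpi_{\mathfrak e}$ be the product of the uniformizers at the primes dividing $\mathfrak e$. Then
\[
  E_\fv(n(x)a(y),\chi)=\sum_{\mathfrak e\mid\fq}\lambda_{\mathfrak e}\,E\big(n(x)a(y\varpi_{\mathfrak e}^{-1}),\chi\big),\qquad
  \sum_{\mathfrak e\mid\fq}|\lambda_{\mathfrak e}|\ll(N\fq)^{-1/2+\ve}.
\]
The same identity holds for the constant terms. Since $|y\varpi_{\mathfrak e}^{-1}|\geq|y|$, the result follows from Theorem \ref{thm:upper}. \qed

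\begin{remark}
Over a CM field, the two exponents in Theorem \ref{thm:level} are sharp simultaneously. Take $\chi$ as in Theorem \ref{thm:lower} with $T$ large, $\fv=(1)$, and $\fq$ prime with $N\fq\geq T^\delta$ for a fixed $\delta>0$. Then $|\lambda_{(1)}|\asymp(N\fq)^{-1/2}$ and $\lambda_\fq\ll(N\fq)^{-1}$. Theorems \ref{thm:upper} and \ref{thm:lower} give a point with $|y|\asymp1$ at which $|E_\fv-E_\fv^0|\gg(N\fq)^{-1/2}T^{1/2-\ve}$.
\end{remark}

\section{Proof of Theorem \ref{thm:dihedral}}\label{sec:dihedral}

By reduction theory, it is enough to consider $g=n(x)a(y)$ with $x\in F_\infty$, $|y|\gg1$, and the finite part of $y$ in a fixed finite set. Let $\mathfrak b$ be the product of $\fd$ and the ideal of $y$. The Fourier expansion is
\[
  \phi_\chi(g)=\rho\,|y|^{1/2}\sum_{m\in F^\times}\psi(mx)\sum_{N_{F'/F}\mathfrak A=m\mathfrak b}\chi(\mathfrak A)\prod_v|my_v|_v^{is_v}\frac{K_{2it_v}(4\pi|m_vy_v|)}{|\Gamma(1+2it_v)|},
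\]
where $\mathfrak A$ runs over integral ideals of $F'$. By the Rankin--Selberg method, $|\rho|^{-2}$ is comparable to the value at $1$ of the adjoint $L$-function. That value is a fixed multiple of $L_{F'}(1,\chi/\chi^\sigma)$. So \eqref{eq:L1} gives $\rho\ll T^\ve$.

Write $\mathfrak A=\xi\mathfrak C^{-1}$, where $\mathfrak C$ runs over representatives of the ideal classes of $F'$ and $0\neq\xi\in\mathfrak C$. Then $m=\mu N_{F'/F}\xi$, where $\mu$ generates $(\mathfrak b\,N_{F'/F}\mathfrak C)^{-1}$. The norms of units have finite index in $\cO^\times$, so we may take $\mu$ from a finite set of representatives. Then $\xi$ is determined modulo the group $U$ of units of relative norm $1$. Note that $\chi((\xi))=\chi_\infty(\xi)^{-1}$.

Identify $F'_\infty$ with $F_\infty^2$, and put $\cL=(\mu y_\infty)^{1/2}\mathfrak C$. This is an ideal lattice for $F'$, with covolume $A\asymp|y|$. We are left with $O(1)$ sums of the form
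\[
  S=A^{1/2}\sum_{\xi\in(\cL\smallsetminus0)/U}\psi_\infty(x\xi_1\xi_2/y_\infty)\prod_v\Big|\frac{\xi_{2,v}}{\xi_{1,v}}\Big|^{2it_v}\frac{K_{2it_v}(4\pi|\xi_{1,v}\xi_{2,v}|)}{|\Gamma(1+2it_v)|}.
\]
Take $z=z_v$ as in \eqref{eq:z} and drop the index $v$. The standard integral for the Bessel function gives
\[
  \Big|\frac{\xi_2}{\xi_1}\Big|^{2it}K_{2it}(4\pi|\xi_1\xi_2|)=\frac{z^{2it}}2\int_0^\infty\exp\big(-2\pi(\beta z|\xi_1|^2+\beta^{-1}\overline z|\xi_2|^2)\big)\beta^{2it}\frac{d\beta}\beta.
\]
By Stirling's formula, $|z_v^{2it_v}/\Gamma(1+2it_v)|\asymp T_v^{-1/2}$. A unit $u\in U$ acts on the variables $\beta_v$ through multiplication by $|u_{1,v}|^2$. By Dirichlet's unit theorem, this action has finite kernel and compact quotient. Unfolding, we obtain
\begin{equation}\label{eq:S}
  S\ll A^{1/2}\,T^{-1/2}\,\bE\,\Big|\sum_{0\neq\xi\in\cL}\Psi(\xi)\Big|.
\end{equation}
Here the $\beta_v$ are independent and uniform in a fixed compact subinterval of $(0,\infty)$. The function $\Psi$ is a packet with center $0$ and scale $M_v=T_v^{1/2}$, so that $\Nm M=T$. Its Hessian is
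\[
  H_v=H_v^x+\operatorname{diag}(b_v,-\gamma_v^2/b_v),\qquad\gamma_v=2\Im z_v,\quad b_v=-\gamma_v\beta_v.
\]
The term $H^x$ comes from $\psi_\infty$ and does not depend on $\beta$. By \eqref{eq:S}, it suffices to show that
\begin{equation}\label{eq:goal2}
  \bE\,\Big|\sum_{0\neq\xi\in\cL}\Psi(\xi)\Big|\ll T^{1+\ve}A^{-1/2}.
\end{equation}

If $A>T^2$, then Lemma \ref{lem:ideal} for the field $F'$ bounds the sum by $T^2/A\leq TA^{-1/2}$.

Suppose that $A\leq T^2$. We may then include $\xi=0$, at a cost $O(1)$. For $(\xi,\eta)\in\cL\times\cL^*$, put
\[
  \eta'=\eta-H^x\xi,\qquad\tilde\xi=(\xi_1,\eta_2'/\gamma),\qquad\tilde\eta=(\eta_1',-\gamma\xi_2).
\]
The points $(\tilde\xi,\tilde\eta)$ form a lattice $\Lambda$ of covolume $1$ which does not depend on $\beta$. We have
\[
  \tilde\eta-b\tilde\xi=\Big(\eta_1'-b\xi_1,\ -\frac b\gamma\Big(\eta_2'+\frac{\gamma^2}b\xi_2\Big)\Big),
\]
and $|b_v|\asymp|\gamma_v|\asymp1$. By \eqref{eq:Mink}, it follows that $\cN(\cL;X,H)\asymp\alpha(g_{X,b}\Lambda)$ whenever all $X_v\geq1$, where we take $J_v=1$.

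Choose $1\leq X_v\leq M_v$ with $(\Nm X)^2=\max(A,1)\asymp A$. At this scale, Lemma \ref{lem:ideal} for $F'$ leaves $O(1)$ choices for $\xi$, and then $O(1)$ choices for $\eta$. Thus $\cN(\cL;X,H)\ll1$. Lemma \ref{lem:scales} gives $\bE\,\cN(\cL;M,H)^{1/2}\ll T^\ve$, and \eqref{eq:goal2} follows from Lemma \ref{lem:Weyl}. \qed

\end{document}
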